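\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\g}{\mathfrak g}
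\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Mbar}{\bar M}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ad}{ad}

\title[Central $L$-values of symplectic type]
{On the nonvanishing of central $L$-values of symplectic type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom

\begin{abstract}
Let $G$ be the special orthogonal group of a positive definite rational
quadratic form in $2n+1$ variables. For every $n$ and every fixed level,
we prove that the standard $L$-function is nonzero at the central point
for a positive proportion of the automorphic representations of $G$,
ordered by weight. For $n\equiv0,3\pmod4$, this gives the same conclusion
for the regular algebraic cuspidal representations of $\GL_{2n}$ of
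symplectic type and level one. No moment of $L$-values is computed.
Instead, we prove a zero estimate for polynomials in Hecke operators
acting on mod $p$ measures, and apply it to the measure given by a period
over $\SO_{n+1}$.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Historical background}

The heuristics of Katz and Sarnak \cite{KS99} predict that, in a natural
family of cuspidal representations of $\GL_{2n}$ of symplectic type,
almost every member with root number $+1$ has nonzero central $L$-value.
A basic problem is to prove nonvanishing for a positive proportion.
We consider the families of fixed level and growing weight.

For $n=1$, Iwaniec and Sarnak \cite{IS00} obtained a positive proportion
on average over the weight. Luo \cite{Lu15} and Balkanova and Frolenkov
\cite{BF21} treated individual weights. These proofs compare mollified
first and second moments. The recent preprints \cite{Pr26} study the same
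family through congruences for forms of half-integral weight.
For $n=2$, Kowalski, Saha and Tsimerman \cite{KST12} and Blomer
\cite{Bl19} studied weighted averages of spinor $L$-functions in the
subfamily of scalar weights.

Much less is known in higher rank. Shin and Templier \cite{ShT16}
determined the distribution of low-lying zeros, but for test functions
whose Fourier support is too small to give nonvanishing. Equidistribution
of periods gives averages and nonvanishing results for Rankin--Selberg
$L$-functions of $\SO_{r+1}\times\SO_r$; see \cite{NV21,No26}.
To our knowledge, a positive proportion of nonzero central values in the
full family of growing weight was not known for any $n\ge2$.

We prove such a result for every $n$. We bound from below the dimension
of the Hecke module generated by one period, and we do so after reduction
modulo an auxiliary prime.

\subsection{The family of growing weight}

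Let $V$ be a positive definite quadratic space over $\Q$ of dimension
$2n+1\ge3$. Put $G=\SO(V)$ and
\[
N=n^2,\qquad d=n(n+1),\qquad m=N+d=\dim G.
\]
Fix a compact open subgroup $K\subseteq G(\A_f)$ and a decomposition of
$L^2(G(\Q)\backslash G(\A))$ into irreducible representations $\pi$.
The \emph{weight} of $\pi$ is the highest weight
$\lambda=(\lambda_1\ge\cdots\ge\lambda_n\ge0)$ of
$\pi_\infty\simeq V_\lambda$. Let $\cF(k)$ be the set of summands with
$\pi^K\ne0$ and $\lambda_1\le k$. There are $O(\dim V_\lambda)=O(k^N)$ of
them in each weight, so
\begin{equation}\label{eq:size}
\#\cF(k)=O(k^d).
\end{equation}

Fix a subspace $U\subseteq V$ of dimension $n$, and put
$H=\SO(U^\perp)$. For a large prime $p$ we have $K=K^pG(\Z_p)$. Put
\[
\cX=G(\Q)\backslash G(\A_f)/K^p,\qquad
K(p^l)=\ker\bigl(G(\Z_p)\to G(\Z/p^l)\bigr),
\]
and write $\Gamma=K(p)$ and $\Gamma_H=\Gamma\cap H(\Z_p)$.
Let $h=\#(\cX/\Gamma)$, let $\F$ be a finite field of characteristic $p$
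with more than $h$ elements, and put $\cO=W(\F)$.
We use the modules of measures
\[
M=\cO[[\cX]],\qquad
M_H=\cO[[\cX/\Gamma_H]]=\varprojlim_l\cO[\cX/\Gamma_HK(p^l)],
\]
and their reductions $\Mbar$ and $\Mbar_H$ modulo $p$.

Let $S$ be a sufficiently large finite set of primes, containing $p$.
For $\ell\notin S$, let $T_\ell$ be the Kneser neighbour operator. Its
eigenvalue on $\pi$ is $\ell^{n-1/2}$ times the trace of the Satake
parameter in $\mathrm{Sp}_{2n}(\C)$. Let $\T$ be the closed
$\cO$-subalgebra of $\End_{\cO[[\Gamma]]}(M)$ generated by these
operators.

\subsection{Main results}

The first result is a zero estimate. It says that a polynomial of degree
$q$ in suitable Hecke operators cannot make a given measure vanish beyond
level $O(q)$.

\begin{theorem}\label{thm:A}
Let $p$ be sufficiently large. There are $y_1,\ldots,y_d\in\T$ and $C>0$
with the following property. For every nonzero $\mu\in\Mbar_H$ there is a
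constant $C_\mu$ such that, for every nonzero polynomial $f$ in $d$
variables over $\F$, the image of $f(y_1,\ldots,y_d)\mu$ in
$\F[\cX/\Gamma_HK(p^l)]$ is nonzero whenever $p^l>C\deg f+C_\mu$.
\end{theorem}

The number of variables here equals the exponent in \eqref{eq:size}.
We apply the theorem to the period over $H$. This period computes a
Fourier coefficient of the theta lift to $\Mp_{2n}$, and the theta lift
detects the central value.

\begin{theorem}\label{thm:B}
For every $V$ and $K$ there is $c>0$ such that, for all sufficiently
large $k$, at least $ck^{n(n+1)}$ distinct cuspidal representations $\Pi$
of $\GL_{2n}(\A)$ are transfers of members of $\cF(k)$ and satisfy
$L(\frac12,\Pi)\ne0$. In particular, the standard $L$-function is nonzero
at $\frac12$ for a positive proportion of $\cF(k)$.
\end{theorem}

We give no explicit value of $c$, and we do not reach the proportion
predicted in \cite{KS99}. Both theorems use the endoscopic
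classification, in the form stated in Theorem \ref{thm:arthur}. They
therefore share its dependence on the twisted weighted fundamental lemma;
see \cite{AGIKMS}.

We outline the proof of Theorem \ref{thm:A}. The graded ring of
$\F[[\Gamma]]$ is the ring of polynomial functions on the Lie algebra
$\g$. The symbols of the Casimir operators produce $d$ particular
polynomials $c_{ij}$, the coefficients of $\tr(x+sx^{(p)})^{2i}$. Their
common zero locus has dimension at most $N$, and Sen theory turns this
into a bound for the residual Hecke eigenspaces. Hecke nilpotence and a
count of generators then show that $\Mbar/f(y)\Mbar$ has multiplicity
$O(\deg f)$. It follows that there are $d$ algebraically independent
symbols of Hecke operators. By \eqref{eq:size} there is no room for a
further independent symbol, so Hecke symbols are algebraic over the field
of the $c_{ij}$. Since the $c_{ij}$ stay independent on $\h^\perp$, the
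multiplicity bound survives the passage from $\Mbar$ to $\Mbar_H$.

Several of these steps adapt known methods. The use of Casimir symbols to
bound Gelfand--Kirillov dimension is due to Dospinescu, Pa\v sk\=unas and
Schraen \cite{DPS23,DPS25}. Sorgdrager \cite{So26a,So26b} obtained sharp
bounds for $\GL_2$, also in families, by comparing filtrations on
distribution algebras with the filtration modulo $p$. Section
\ref{sec:filtrations} and Proposition \ref{prop:eigenspace} follow his
strategy. Combining nilpotence with a Hilbert--Samuel count is the method
of Bella\"iche and Medvedovsky \cite{Me18}. We use it in the form of
Truong \cite[Lemmas 3.1 and 4.6]{Tr26}, where a socle inequality replaces
$q$-expansions. The determinant in Section \ref{sec:det} is that of Sato
and Kashiwara \cite{SK75}.

For some $n$, the result can be stated on $\GL_{2n}$ in level one.

\begin{corollary}\label{cor:levelone}
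Let $n\equiv0$ or $3\pmod4$. Consider the cuspidal representations $\Pi$
of $\GL_{2n}(\A)$ of symplectic type, unramified at every finite place,
whose infinitesimal character consists of $2n$ distinct elements of
$\frac12+\Z$ of absolute value at most $k$. For large $k$, the proportion
of them with $L(\frac12,\Pi)\ne0$ is at least a positive constant
depending only on $n$.
\end{corollary}

\subsection{Notation and conventions}

Put $E=\cO[1/p]$, normalize $v(p)=1$, and fix an isomorphism
$\overline E\simeq\C$. Groups act on measures on the right, and Hecke
operators are written on the left. Integral models are taken with respect
to an orthogonal basis of $V$ adapted to $U\oplus U^\perp$.
We identify $\g$ with its dual by the trace form. We write $\h$ for the
Lie algebra of $H$ and $\h^\perp\subseteq\g$ for its orthogonal
complement.

Filtrations are decreasing, and $\sigma(a)$ denotes the symbol of $a$.
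We use the standard properties of good filtrations, characteristic
varieties and microlocalization over complete filtered rings with
commutative noetherian graded ring; see \cite{LO96}. Implied constants
may depend on $V$, $U$, $K$ and $p$.

\section{Automorphic measures and their filtrations}

We first choose $p$. We then put two kinds of filtration on $M$, one
modulo $p$ and one in characteristic zero, and compare them. The section
ends with the relation between Casimir and Hecke operators that comes
from Galois representations.

\subsection{Pencils of matrices and the choice of \texorpdfstring{$p$}{p}}

Let $\mathcal B\subseteq\g\times\g$ be defined by the identities
$\tr(x+sy)^{2i}=0$ in $s$, for $1\le i\le n$. Over $\C$, it is the set of
pairs all of whose linear combinations are nilpotent, the nilpotent
bicone of \cite{CM09}. The next lemma is a variant of the isotropy of the
global nilpotent cone \cite{Gi01}.

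\begin{lemma}\label{lem:bicone}
For nilpotent orbits $O,O'\subseteq\g_\C$,
\[
\dim\bigl(\mathcal B\cap(O\times O')\bigr)\le N+\tfrac12(\dim O+\dim O').
\]
\end{lemma}

\begin{proof}
Let $\widetilde{\mathcal N}\to\mathcal N$ be the Springer resolution of
the nilpotent cone. It is the moment map for the exact symplectic form
$\widetilde\omega$ on $\widetilde{\mathcal N}$. An exact holomorphic form
on a smooth projective variety is zero, so subvarieties of Springer
fibres are isotropic. A map from a smooth variety to
$\widetilde{\mathcal N}$ lying over one orbit is locally of the form
$g\cdot\Psi_0$, where $g$ takes values in $G(\C)$ and $\Psi_0$ in one
fibre. The moment map identity then shows that the pullbacks of
$\widetilde\omega$ and of the Kirillov form agree.

Let $Z$ be smooth and irreducible, and let $\Phi:Z\to\mathcal N$ be a
morphism. A dense open subset of $Z$ maps to one orbit. Pulling back the
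Kirillov form gives a rational $2$-form $\omega_\Phi$. Choose a proper
surjective generically finite map $Z'\to Z$, with $Z'$ smooth, on which
$\Phi$ lifts to $\Psi:Z'\to\widetilde{\mathcal N}$. The pullback of
$\omega_\Phi$ is $\Psi^*\widetilde\omega$, so $\omega_\Phi$ is regular.
Moreover $\omega_\Phi|_{Z_1}=\omega_{\Phi|Z_1}$ for every smooth
irreducible $Z_1\subseteq Z$. Indeed, both forms pull back to
$\Psi^*\widetilde\omega$ on a smooth subvariety of $Z'$ dominating $Z_1$.

Now let $Z\subseteq\mathcal B\cap(O\times O')$ be smooth and irreducible.
After shrinking $Z$, we may assume that $x+y$ lies in one orbit $O''$.
Apply the construction to the map $ax+by$ on $Z\times\C^2$, and let
$\omega_{a,b}$ be the restriction to $Z\times\{(a,b)\}$. This form
depends polynomially on $(a,b)$. It is homogeneous of degree one, as the
Kirillov form is. Hence $\omega_{1,1}=\omega_{1,0}+\omega_{0,1}$. Thus
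$(x,y)\mapsto(x,y,x+y)$ embeds $Z$ as an isotropic subvariety of
$O\times O'\times O''$, with the sign of the last form reversed. Since
$\dim O''\le2N$, the bound follows.
\end{proof}

Over $\F_p$, write $x\mapsto x^{(p)}$ for the Frobenius of $\g$, and
define polynomials $c_{ij}$ on $\g$ by
\begin{equation}\label{eq:cij}
\tr\bigl(x+sx^{(p)}\bigr)^{2i}=\sum_{j=0}^{2i}c_{ij}(x)s^j,
\qquad1\le i\le n.
\end{equation}
Note that $c_{i,2i}=c_{i0}^p$. Let $\mathbf c$ be the tuple of the $d$
polynomials $c_{ij}$ with $j<2i$, and let $Y\subseteq\g_{\F_p}$ be their
common zero locus.

\begin{proposition}\label{prop:pencil}
For all sufficiently large $p$, the following hold.
\begin{enumerate}
\item $\dim Y\le N$.
\item The restrictions to $\h^\perp$ of the entries of $\mathbf c$ are
algebraically independent.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), let $Z\subseteq\mathcal B$ be the constructible set where
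$\ad x$ and $\ad y$ have equal rank. By Lemma \ref{lem:bicone} and
$G$-equivariance, the fibres of the second projection $Z_\C\to\g_\C$ have
dimension at most $N$. By generic smoothness, $Z_\Q$ is a finite union of
locally closed subvarieties $Z_\alpha$ on whose tangent spaces the
differential of this projection has kernel of dimension at most $N$.
The covering and the bound persist modulo all large $p$.

For $x\in Y$, we have $(x,x^{(p)})\in Z$. Hence a smooth dense open subset
of each reduced component of $Y$ maps into one $Z_\alpha$. The
differential of this map is $\xi\mapsto(\xi,0)$, which proves (1).

For (2), let $A_{ij}(x,y)\in\g$ be the coefficient of $s^j$ in
$(x+sy)^{2i-1}$. The gradient in $x$ of the coefficient of $s^j$ in
$\tr(x+sy)^{2i}$ is $2iA_{ij}$. Over $\C$, identify $V$ with the
representation $\mathrm{Sym}^{2n}$ of $\mathfrak{sl}_2$, so that
$U^\perp$ and $U$ are spanned by alternate weight vectors. The standard
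nilpotent elements $e,f$ interchange these two spaces. Thus $e$, $f$ and
all $A_{ij}(e,f)$ lie in $\h^\perp$.

We have $\g_\C=\bigoplus_{i=1}^n\mathrm{Sym}^{4i-2}$. The equivariant map
$\mathrm{Sym}^{2i-1}(\mathfrak{sl}_2)\to\g_\C$ given by the $(2i-1)$th
power lands in the first $i$ summands. Since $e^{2i-1}\ne0$, its $i$th
component is a nonzero multiple of the multiplication of binary forms.
The $i$th components of the $A_{ij}(e,f)$ are therefore proportional to
the coefficients in $s$ of $(\xi_1^2-s\xi_2^2)^{2i-1}$. It follows that
the $d$ vectors $A_{ij}(e,f)$ are linearly independent.

The trace form is nondegenerate on $\h^\perp$. So some $d\times d$ minor
$R(x,y)$ of the Jacobian matrix in $x$ is a nonzero polynomial on
$\h^\perp\times\h^\perp$. For large $p$, it is nonzero modulo $p$ and has
degree less than $p$, so that $R(x,x^{(p)})\ne0$. This is a minor of the
Jacobian matrix of $\mathbf c|_{\h^\perp}$, and (2) follows.
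\end{proof}

From now on, $p>2n+2$ is a prime for which Proposition \ref{prop:pencil}
holds, the chosen lattice in $V$ is unimodular, and $K=K^pG(\Z_p)$.

\subsection{Measures and algebraic forms}\label{sec:measures}

The group $\Gamma=\exp(p\g(\Z_p))$ is uniform. It is torsion-free, so it
acts freely on $\cX$. Put $\Lambda=\cO[[\Gamma]]$ and
$\Omega=\F[[\Gamma]]$, with maximal ideals $\m_\Lambda$ and $\m$.
Orbit representatives $\gamma_1,\ldots,\gamma_h$ identify $M$ with
$\Lambda^h$. Hecke operators act by left multiplication by matrices.

Choose a basis $\partial_1,\ldots,\partial_m$ of $p\g(\Z_p)$ whose last
$\dim H$ members span $p\h(\Z_p)$. Put $g_j=\exp\partial_j$ and
$b_j=g_j-1$. The ordered monomials $\gamma_ib^\alpha$ form a topological
basis of $M$. They are dual to the Mahler functions $e_{i,\alpha}$, where
$e_{i,\alpha}$ is supported on $\gamma_i\Gamma$ and
\[
e_{i,\alpha}(\gamma_ig_1^{\xi_1}\cdots g_m^{\xi_m})
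=\prod_j\binom{\xi_j}{\alpha_j}.
\]
The monomials not involving the last $\dim H$ variables form a
topological basis of $M_H$.

Write $\ord$ for the $\m$-adic order. With $x_j=\sigma(b_j)$, we have
\[
\gr\Omega=\F[x_1,\ldots,x_m]=\F[\g],\qquad
\gr\Mbar_H=\F[\h^\perp]^h,
\]
where $\Mbar_H=\F[[\Gamma/\Gamma_H]]^h$ is viewed as a left module.
For $|\alpha|<p^{l-1}$, the reduction of $e_{i,\alpha}$ is invariant under
$K(p^l)$. Hence, for $\mu\in\Mbar_H$,
\begin{equation}\label{eq:level-order}
\mu\text{ has zero image in }\F[\cX/\Gamma_HK(p^l)]
\quad\Longrightarrow\quad\ord\mu\ge p^{l-1}.
\end{equation}

The kernel of the action of $\T$ on $M/M\m_\Lambda=\F^h$ is topologically
nilpotent. Thus $\T$ is semilocal, and its Jacobson radical $J$ satisfies
$J^hM\subseteq M\m_\Lambda$. Since $\T$ commutes with $\Lambda$,
iteration gives the nilpotence bound
\begin{equation}\label{eq:nilpotence}
J^{hj}M\subseteq M\m_\Lambda^j\qquad(j\ge1);
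\end{equation}
compare \cite[Lemma 3.1]{Tr26}.

Let $\cA_k$ be the space of $E$-valued functions on $\cX$ that are given
on each orbit $\gamma_i\Gamma$ by a polynomial of degree at most $k$ in
the matrix entries. It is stable under $\T$ and $\g$. By
\cite[\S3.2]{Em06}, its elements are sums of functions
\begin{equation}\label{eq:algebraic}
g\longmapsto\langle v^*,g_p^{-1}F(g)\rangle,
\qquad v^*\in V_\lambda^*,\quad\lambda_1\le k,
\end{equation}
where $F:G(\A_f)/K^p\Gamma\to V_\lambda(\overline E)$ is
$G(\Q)$-equivariant. Replacing $g_p$ by $g_\infty$ gives a complex
automorphic form with the same Hecke action. Therefore $\T$ and the centre
of the enveloping algebra act semisimply on $\cA_k$. By \eqref{eq:size} at
level $K^p\Gamma$, they have $O(k^d)$ joint eigensystems there. The union
of the $\cA_k$ is dense in $C^0(\cX,E)$.

On each orbit we use the matrix coordinate $\eta=(g-1)/p$.

\begin{lemma}\label{lem:mahler}
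The function $e_{i,\alpha}$ is the sum of an element of $\cA_k$ and a
restricted power series in $\eta$ whose coefficients have valuation at
least $k/2-|\alpha|$.
\end{lemma}

\begin{proof}
Put $\theta=(p-2)/(p-1)\ge\frac12$. Consider tuples of power series
without constant term whose coefficients in degree $r$ have valuation at
least $\theta(r-1)$. This class is closed under composition, and under
inversion when the linear part is the identity. It contains
$p^{-1}\log(1+p\eta)$ and $p^{-1}\log(g_1^{\xi_1}\cdots g_m^{\xi_m})$.
So each $\xi_j$ is given by such a series in $\eta$. The coefficients of
$e_{i,\alpha}$ in degree $r$ then have valuation at least
$\theta(r-|\alpha|)-v(\alpha!)\ge\theta r-|\alpha|$.
\end{proof}

\subsection{The residual and analytic filtrations}\label{sec:filtrations}

Let $t_1,\ldots,t_r\in J$, and let $w=(w_1,\ldots,w_r)$ be a tuple of
positive integers. Letting $T_j$ act as $t_j$ makes $M$ a finitely
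generated module over $\Lambda_T=\Lambda[[T_1,\ldots,T_r]]$.
Filter $\Omega_T=\Lambda_T/p$ by giving degree $1$ to each $b_j$ and
degree $w_j$ to $T_j$. Its graded ring is $\F[x,\tau]$, where
$\tau_j=\sigma(T_j)$. Write $\Ch_w(L)$ for the characteristic variety of
a finitely generated $\Omega_T$-module $L$. It contains the
characteristic variety of each subquotient of $L$.

For rational $0<\rho<1$, put
\[
v_\rho\Bigl(\sum a_{\alpha\beta}b^\alpha T^\beta\Bigr)
=\min\bigl(v(a_{\alpha\beta})+\rho(|\alpha|+w\cdot\beta)\bigr).
\]
Let $D_\rho$ and $B_\rho$ be the completions of $\Lambda[1/p]$ and
$\Lambda_T[1/p]$. By \cite[\S4]{ST03}, $v_\rho$ is a valuation, the
inverse limit $D$ of the $D_\rho$ is the algebra of locally analytic
distributions on $\Gamma$, and
\[
\gr B_\rho=\F[\epsilon^{\pm1}][x,\tau],\qquad\epsilon=\sigma(p).
\]
We extend $v_\rho$ to $M\otimes_\Lambda D_\rho=D_\rho^h$ by taking the
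minimum over the coordinates.

\begin{definition}
The pair $(w,\rho)$ is \emph{good} if $M$ has finitely many generators
$\mu_j$ over $\Lambda_T$, with assigned degrees, such that the quotient
filtration on $M_\rho=M\otimes_{\Lambda_T}B_\rho$ has graded module with
support $\Ch_w(\Mbar)\times\mathbb G_m$.
\end{definition}

Suppose that $(w,\rho)$ is good, and that $a\in B_\rho$ has a symbol not
vanishing identically on this support. Then $\sigma(a)$ does not kill all
the classes of the $\mu_j$. Writing $v_\rho$ also for the filtration on
$M_\rho$, we obtain
\begin{equation}\label{eq:good}
\min_jv_\rho(\mu_ja)\le v_\rho(a)+O(1),
\end{equation}
with a constant independent of $a$.

\begin{lemma}\label{lem:good}
\begin{enumerate}
\item For fixed $w$, the pair $(w,\rho)$ is good for all small $\rho$.
\item There is $\omega>0$ such that $(w,\rho)$ is good whenever
$w_1=\cdots=w_r$ is sufficiently large and $\rho w_1\le\omega$.
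\end{enumerate}
\end{lemma}

\begin{proof}
We use the following observation. Let $F_2\to F_1\to F_0$ be a complex of
filtered free modules, with discrete set of degrees, whose graded complex
is exact at $F_1$. Then $\gr$ commutes with the cokernel of $F_1\to F_0$.
Indeed, if an element of $F_1$ has smaller degree than its image, we may
raise its degree by subtracting an element coming from $F_2$.

For (1), choose a filtered free resolution of $\Mbar$ whose graded
complex is a resolution of $\gr\Mbar$. Since $M$ has no $p$-torsion,
Nakayama's lemma lifts its first terms to an exact sequence
$F_2\to F_1\to F_0\to M\to0$ over $\Lambda_T$. A matrix entry of
prescribed degree $e$ has the form $a_0+pa_1$, where all monomials of
$a_0$ have degree at least $e$. If $\rho e<1$, the term $pa_1$ does not
contribute in degree $\rho e$. So, for small $\rho$, the graded complex
over $B_\rho$ is obtained from the one over $\Omega_T$ by adjoining
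$\epsilon^{\pm1}$. The observation gives
$\gr M_\rho=(\gr\Mbar)[\epsilon^{\pm1}]$.

For (2), we need one resolution that works for all large $w_1$. Grade
$\Mbar$ first $(T_1,\ldots,T_r)$-adically and then $\m$-adically. Choose
a bigraded free resolution of the result over $\F[x,\tau]$. Lift it to a
graded resolution over $\Omega[\tau]$, and then to a resolution of $\Mbar$
over $\Omega_T$. Each entry of the first two matrices has a prescribed
bidegree $(e_1,e_2)$ in $(T,b)$. It differs from the original entry by
monomials of lexicographically larger bidegree. If $w_1$ exceeds all the
$e_2$, these monomials have weighted degree greater than $w_1e_1+e_2$.
The graded complex for $w$ is then the one we started with. The proof of
(1) applies when $\rho(w_1e_1+e_2)<1$ for all entries, which holds when
$\rho w_1$ is small.
\end{proof}

We next compute the symbols of the Casimir operators. Identify the dual
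of $p\g(\Z_p)$ with $\g(\Z_p)$. The polynomial $\tr x^{2i}$ is then an
invariant element of $\mathrm{Sym}^{2i}(p\g(\Z_p))$. Let $z_i$ be its
symmetrization. This is a $\Z_p$-linear combination of words of length
$2i$ in the $\partial_j=\log(1+b_j)$, and it is central in $D$.

Put $\rho_l=1/(p^l(p-1))$. For $\rho=\rho_l$, the terms of least valuation
in $\log(1+b_j)$ are $b_j^{p^l}/p^l$ and $b_j^{p^{l+1}}/p^{l+1}$.
Consequently,
\begin{equation}\label{eq:casimir}
v_{\rho_l}(z_i)=2i\Bigl(\frac1{p-1}-l\Bigr),\qquad
\sigma(z_i)=\epsilon^{-2il}\sum_{j=0}^{2i}c_{ij}(x)^{p^l}\epsilon^{-j}.
\end{equation}

\subsection{Galois representations and Casimir operators}

We quote the following results. Parts (1) and (2) are in \cite{Sh24},
which builds on \cite{Ar13,CH13}. Part (3) follows from \cite{Is24} and
the temperedness theorem of \cite{Ca12}.

\begin{theorem}\label{thm:arthur}
Let $\pi$ be an automorphic representation of $G$ of weight $\lambda$
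with $\pi^{K^p}\ne0$. Put $a_j=\lambda_j+n-j+\frac12$.
\begin{enumerate}
\item There is an Arthur parameter $\psi=\boxplus_i\Pi_i[d_i]$ of
dimension $2n$, with each $\Pi_i$ self-dual and cuspidal, whose Satake
parameters outside $S$ are those of $\pi$. Its infinitesimal character is
$\{\pm a_j\}$.
\item There is a continuous $2n$-dimensional representation $r_\pi$ of
$G_{\Q,S}$ over $\overline E$ such that $\tr r_\pi(\mathrm{Frob}_\ell)$ is
the eigenvalue of $T_\ell$. With a suitable sign convention, its
Hodge--Tate weights are $n-\frac12\pm a_j$.
\item If all $d_i=1$, then the $\Pi_i$ are of symplectic type and
tempered, and each $\pi_v$ lies in the tempered $L$-packet of $\psi_v$.
\end{enumerate}
\end{theorem}

Let $\mathcal R_r$ be the ring of power series over $E$ that converge on
the open unit polydisc in $T_1,\ldots,T_r$. By \eqref{eq:nilpotence},
substituting elements of $J$ for the $T_j$ makes $\mathcal R_r$ act on
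each $M\otimes_\Lambda D_\rho$. The next result is a form of the
compatibility of infinitesimal characters in \cite{DPS25}.

\begin{proposition}\label{prop:sen}
The ring $\T$ is noetherian. Let $t_1,\ldots,t_r$ generate $J$. For each
$i$, there is a monic polynomial $P_i(T,Z)\in\mathcal R_r[Z]$ such that
$P_i(t,z_i)$ annihilates $M\otimes_\Lambda D$.
\end{proposition}

\begin{proof}
The eigensystems in the $\cA_k$ embed the compact ring $\T$ in a product
of copies of $\overline E$. In particular, $\T$ is reduced. By
Chebotarev, the traces of the $r_\pi$ define a continuous pseudocharacter
$G_{\Q,S}\to\T$. Its values generate $\T$ topologically. Each local
factor of $\T$ is thus a quotient of a universal pseudodeformation ring,
and is noetherian by \cite{Ch14}. Hence $\T$ is finite over
$\cO[[T_1,\ldots,T_r]]$, and the ring of functions on its rigid generic
fibre is $\T\otimes_{\cO[[T]]}\mathcal R_r$.

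The power sums of the Hodge--Tate--Sen weights belong to this ring. To
see this, note that the Cayley--Hamilton algebra of the pseudocharacter
is finite over $\T$ \cite[Proposition 3.6]{WE18}. Over an affinoid
algebra $A$ of the generic fibre, it becomes a Banach algebra $B$. Sen
\cite{Se93} attaches to $G_{\Q_p}\to B^\times$ an element
$\Theta\in\C_p\widehat\otimes B$, compatibly with specialization, whose
Galois translates are conjugate to it. The traces of its powers are
Galois invariant, so they lie in $A$. They glue as $A$ varies.

By the Harish-Chandra isomorphism, $z_i$ acts on $V_\lambda$ by a fixed
symmetric polynomial in the $a_j^2$. Theorem \ref{thm:arthur}(2) now gives
$\zeta_i\in\T\otimes\mathcal R_r$ that acts as $z_i$ on every $\cA_k$.
For $\mu\in M$, the distribution $\zeta_i\mu-\mu z_i$ kills every $\cA_k$.
By Lemma \ref{lem:mahler} and continuity, it kills every $e_{i,\alpha}$,
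so it is zero. Take for $P_i$ an equation of integral dependence of
$\zeta_i$ over $\mathcal R_r$.
\end{proof}

\section{Residual eigenspaces and nilpotence}

In this section we construct the operators $y_1,\ldots,y_d$ of Theorem
\ref{thm:A}. For a finitely generated $\Omega$-module $L$, the function
$j\mapsto\dim_\F L/L\m^j$ is eventually polynomial. Its degree is denoted
by $\dim L$. If $\dim L\le m-1$, let $e(L)$ be the coefficient of
$j^{m-1}/(m-1)!$.

\begin{proposition}\label{prop:eigenspace}
Let $L$ be a subquotient of $\Mbar$ as a $\T\otimes\Omega$-module. If
$JL=0$, then $\dim L\le N$.
\end{proposition}

\begin{proof}
Let $t_1,\ldots,t_r$ generate $J$. Fix $l_0$ with $\rho_{l_0}\le\omega$,
in the notation of Lemma \ref{lem:good}(2). For large $l$, take
$\rho=\rho_l$ and $w_j=p^{l-l_0}$. Then $(w,\rho)$ is good, and
$v_\rho(T_j)=\rho_{l_0}$ does not depend on $l$.

The valuations of the coefficients of $P_i$ are therefore independent of
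$l$, while $v_\rho(z_i)\to-\infty$. For large $l$, the symbol of
$P_i(T,z_i)\in B_\rho$ is a power of $\sigma(z_i)$. By Proposition
\ref{prop:sen} and continuity of $M\otimes_\Lambda D_\rho\to M_\rho$, each
$\mu_jP_i(T,z_i)$ lies in every step of the filtration of $M_\rho$. By
\eqref{eq:good}, $\sigma(z_i)$ vanishes on
$\Ch_w(\Mbar)\times\mathbb G_m$. Comparing powers of $\epsilon$ in
\eqref{eq:casimir}, we see that all $c_{ij}$ vanish on $\Ch_w(\Mbar)$.

Since the $T_j$ kill $L$, we get $\Ch_w(L)\subseteq Y\times\{0\}$.
Proposition \ref{prop:pencil}(1) completes the proof.
\end{proof}

\begin{lemma}\label{lem:parameters}
There are $y_1,\ldots,y_d\in J$ with
$\dim\bigl(\Mbar/\sum_iy_i\Mbar\bigr)\le N$.
\end{lemma}

\begin{proof}
Suppose that $i<d$ and that $L=\Mbar/(y_1,\ldots,y_i)\Mbar$ has dimension
at most $m-i$. Let $L'$ be its quotient by the largest $\Omega$-submodule
of dimension less than $m-i$. This submodule is $\T$-stable. Every
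nonzero submodule of $L'$ has dimension $m-i>N$. By Proposition
\ref{prop:eigenspace}, no associated prime of the $\T$-module $L'$
contains $J$.

There are only finitely many associated primes. Indeed, if $\mathfrak p$
is maximal among them, then $L'[\mathfrak p]$ is a nonzero
$\Omega$-submodule that is torsion-free over $\T/\mathfrak p$. Since $L'$
is noetherian over $\Omega$, repeating this gives a finite filtration
whose factors each have one associated prime.

By prime avoidance, some $y_{i+1}\in J$ is injective on $L'$.
Multiplicity in dimension $m-i$ is additive, so $L'/y_{i+1}L'$ and
$L/y_{i+1}L$ have dimension less than $m-i$.
\end{proof}

Fix such a tuple $y$.

\begin{proposition}\label{prop:multiplicity}
There is $C_0>0$ such that, for every nonzero polynomial $f$ in $d$
variables over $\F$, the operator $f(y)$ is injective on $\Mbar$ and
\[
e\bigl(\Mbar/f(y)\Mbar\bigr)\le C_0\deg f.
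\]
\end{proposition}

\begin{proof}
We use the dual form of the socle inequality \cite[Lemma 4.6]{Tr26}.
Put $L=\Mbar/f(y)\Mbar$. Let $R$ be the polynomial ring in $d$ variables
over $\F$, acting through $y$, and let $\mathfrak n$ be the ideal of the
origin. By \eqref{eq:nilpotence}, $L/L\m^j$ is a module over
$R/(f,\mathfrak n^{hj})$. This ring has $\F$-dimension at most
$(hj)^{d-1}\deg f$. By Nakayama's lemma and Lemma \ref{lem:parameters},
the module has $O(j^N)$ generators, uniformly in $f$. Hence
\[
\dim_\F L/L\m^j=O(j^{m-1}\deg f).
\]
This bounds $e(L)$. It also shows that $L$ has rank zero over $\Omega$,
so $f(y)$ is invertible over the skew field of fractions.
\end{proof}

In particular, the algebra $\F[y]\subseteq\End_\Omega(\Mbar)$ is a
polynomial ring in $d$ variables.

\section{Symbols of Hecke operators and the zero estimate}

We now pass from $\Mbar$ to $\Mbar_H$. We attach to each nonzero
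$f\in\F[y]$ a homogeneous polynomial $\Delta(f)$ on $\g$, and reduce
Theorem \ref{thm:A} to the assertion that $\Delta(f)$ does not vanish
identically on $\h^\perp$. We prove this by showing that $\Delta(f)$ is
algebraic over $\F(\mathbf c)$.

\subsection{The determinant}\label{sec:det}

Let $Q$ be the completion, with respect to $\ord$, of the skew field of
fractions of $\Omega$. For a homogeneous prime $\fq\subseteq\F[x]$, let
$\Omega_\fq\subseteq Q$ be the microlocalization of $\Omega$ at $\fq$. It
is complete, and its graded ring is obtained from $\F[x]$ by inverting
the homogeneous elements outside $\fq$.

The symbol is a homomorphism $Q^\times\to\F(x)^\times$. Composing it with
the Dieudonn\'e determinant attaches a homogeneous rational function
$\Delta(a)$ to each automorphism $a$ of a finite-dimensional $Q$-vector
space. Part (1) below is the analogue of the theorem of \cite{SK75}.

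\begin{lemma}\label{lem:det}
Let $a$ be an injective $\Omega$-linear endomorphism of $\Mbar$.
\begin{enumerate}
\item $\Delta(a)$ is a polynomial of degree $e(\Mbar/a\Mbar)$.
\item If $\Delta(a)|_{\h^\perp}\ne0$, then
$\ord(a\mu)\le\ord\mu+\deg\Delta(a)$ for all $\mu\in\Mbar_H$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $\fq$ be a homogeneous prime of height one. For nonzero
$g\in\Omega_\fq$, let $|g|$ be the order of vanishing of $\sigma(g)$ along
$\fq$. If $|g'|\ge|g|$, we can raise $\ord g'$ by subtracting a right
multiple of $g$. By completeness, $\Omega_\fq$ is Euclidean for
$|\cdot|$. Its units are the elements with $|g|=0$.

Elementary column operations over $\Omega_\fq$ thus make $a$ triangular,
with diagonal entries $a_1,\ldots,a_h$. The order of $\Delta(a)$ along
$\fq$ is $\sum_i|a_i|\ge0$. By additivity, this is also the multiplicity
of the cokernel along $\fq$. Multiplying by the degree of $\fq$ and
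summing proves (1). We also see that $a\in\GL_h(\Omega_\fq)$ when
$\Delta(a)\notin\fq$.

For (2), let $\mathfrak p$ be the ideal of $\h^\perp$. An entry of
$a^{-1}$ lies in $\Omega_\fq$ for every homogeneous
$\fq\subseteq\mathfrak p$ of height one. By unique factorization, its
symbol lies in $\gr\Omega_{\mathfrak p}$. Subtracting a lift and
repeating shows that the entry lies in $\Omega_{\mathfrak p}$.

The elementary divisors of $a$ over the valuation ring of $Q$ have
nonnegative orders with sum $\deg\Delta(a)$. So the entries of $a^{-1}$
have order at least $-\deg\Delta(a)$. Since $\gr\Mbar_H$ is free over
$\F[x]/\mathfrak p$, the map
$\Mbar_H\to\Omega_{\mathfrak p}\otimes_\Omega\Mbar_H$ preserves orders.
Applying $a^{-1}$ to $a\mu$ in the latter module gives (2).
\end{proof}

\subsection{Valuations on the Hecke algebra}\label{sec:valuations}

The field $\F(y)$ acts on $\Mbar\otimes_\Omega Q$. Decompose this space
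into indecomposable $(\F(y),Q)$-bimodules. For a summand $W$, write
$\Delta_W$ for the determinant on $W$, and put
\[
\nu_W(t)=\frac{\deg\Delta_W(t)}{\dim_QW},\qquad t\in\F(y)^\times.
\]
Let $u=b_1$, a uniformizer of $Q$. A \emph{lattice} in $W$ means a
lattice over the valuation ring of $Q$. The relative length of $\cL$ and
$t\cL$ is $\deg\Delta_W(t)$ for every lattice $\cL$.

\begin{lemma}\label{lem:valuation}
Let $t\in\F(y)^\times$ and $e\in\Z$. The operator
$a:\xi\mapsto t\xi u^{-e}$ on $W$ is power-bounded if and only if
$\nu_W(t)\ge e$, and topologically nilpotent if and only if $\nu_W(t)>e$.
The function $\nu_W$ is a valuation, and $\nu_W(y_i)>0$.
\end{lemma}

\begin{proof}
The operator $a$ is semilinear for an isometric automorphism of $Q$. Let
$W_1$ be the subspace of vectors with bounded forward orbit. Choose a
complement $W_2$, and write
$a=\left(\begin{smallmatrix}a_1&c\\0&a_2\end{smallmatrix}\right)$.
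Then $a_1$ is power-bounded. By the ultrametric inequality, a vector with
bounded orbit under $a_2$ has bounded orbit under $a$, and so is zero.

Let $\cL\subseteq W_2$ be a lattice. The modules
$\bigcap_{i=0}^ja_2^{-i}\cL$ decrease to zero. By completeness and
Chevalley's lemma, one of them lies in $\cL u$. For this $j$, the order of
each nonzero vector drops under some $a_2^i$ with $1\le i\le j$.
Iterating shows that $a_2^{-1}$ is topologically nilpotent.

The series $\sum_{i\ge0}a_1^ica_2^{-i-1}$ therefore converges to a linear
map. Its graph is an $a$-stable complement of $W_1$, and consists of the
vectors $\xi$ with $a^{-i}\xi\to0$. Both subspaces are stable under
$\F(y)$. Since $W$ is indecomposable, either $a$ is power-bounded or
$a^{-1}$ is topologically nilpotent. Comparing lengths of lattices gives
$\nu_W(t)\ge e$ in the first case and $\nu_W(t)<e$ in the second. Applying
this also to $a^{-1}$ proves both equivalences.

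Sums of commuting power-bounded operators are power-bounded, so the
homomorphism $\nu_W$ is a valuation. The last assertion follows from
\eqref{eq:nilpotence}.
\end{proof}

All the $\nu_W$ are nonnegative on $\F[y]$, and
$\Delta=\prod_W\Delta_W$. Proposition \ref{prop:multiplicity} and Lemma
\ref{lem:det}(1) give
\begin{equation}\label{eq:linear}
0\le\nu_W(f)\le\deg\Delta(f)\le C_0\deg f\qquad(0\ne f\in\F[y]).
\end{equation}

Suppose that $t_1,\ldots,t_r\in\F(y)$ and $w_j\in\Z$ satisfy
$\nu_W(t_j)\ge w_j$. By Lemma \ref{lem:valuation}, there is a lattice
$\cL$ with $t_j\cL\subseteq\cL u^{w_j}$ for all $j$. The $t_j$ induce
commuting $\gr Q$-linear maps $\bar t_j$, of degrees $w_j$, on
\[
\gr W=\bigoplus_{i\in\Z}\cL u^i/\cL u^{i+1}.
\]
We take their joint eigenvalues in an algebraic closure of $\F(x)$. Let
$P$ be a polynomial over $\F$, homogeneous of weighted degree $e$. Then:
\begin{equation}\label{eq:dichotomy}
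\begin{aligned}
&P(\bar t)\text{ is invertible, with determinant }\Delta_W(P(t)),
&&\text{if }\nu_W(P(t))=e,\\
&P(\bar t)\text{ is nilpotent,}&&\text{if }\nu_W(P(t))>e.
\end{aligned}
\end{equation}
An eigenvalue of $\bar t_j$ is $x_1^{w_j}$ times an element algebraic over
the residue field $\kappa=\F(x_2/x_1,\ldots,x_m/x_1)$ of $Q$. So the ideal
of relations of a joint eigenvalue is homogeneous. If $\nu_W(t_j)=w_j$ for
all $j$, then \eqref{eq:dichotomy} identifies it with the ideal of
relations among the initial forms of the $t_j$ for $\nu_W$.

\begin{proposition}\label{prop:independent}
For each summand $W$, there are $t_1,\ldots,t_d\in\F[y]$ with
$\nu_W(t_j)\in\Z_{>0}$ whose initial forms are algebraically independent
over $\F$.
\end{proposition}

\begin{proof}
It suffices to show that the residue field of $\nu_W$ has transcendence
degree at least $d-1$. For then the graded domain of $\F[y]$, whose part
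of degree zero is $\F$, has transcendence degree at least $d$. We may
choose independent homogeneous elements in it and raise them to a power.
Suppose instead that the transcendence degree is at most $d-2$.

By \eqref{eq:linear}, $\nu_W$ takes $O(q)$ values on nonzero polynomials
of degree at most $q$. Hence there is a space of such polynomials, of
dimension $r\gg q^{d-1}$, on whose nonzero elements $\nu_W$ is constant.
There are fewer than $|\F|$ summands $W'$. So the space contains an
element $f_0$ at which every $\nu_{W'}$ attains its minimum. Let
$f_1,\ldots,f_r$ be a basis, and put $a_i=f_i/f_0$.

Each $a_i$ is power-bounded on every summand. We obtain commuting
$h\times h$ matrices $\bar a_i$ over $\kappa$. Consider
\[
R(s_0,\ldots,s_r)=\Delta(f_0)\det\Bigl(s_0-\sum_is_i\bar a_i\Bigr).
\]
At a point of $\F^{r+1}$, its value is either zero or
$\Delta(s_0f_0-\sum_is_if_i)$. In both cases it is a homogeneous
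polynomial in $x$ of degree $j=\deg\Delta(f_0)\le C_0q$. Since $R$ has
degree $h<|\F|$ in the $s_i$, interpolation shows that all its
coefficients are such polynomials.

Let $(\alpha_i)$ be a joint eigenvalue of the $\bar a_i$ coming from $W$.
It generates an extension of $\kappa$ of degree at most $h$. By
\eqref{eq:dichotomy}, the $\alpha_i$ are linearly independent over $\F$
and generate a field of transcendence degree at most $d-2$. The field of
constants of $\kappa(\alpha)$ has degree at most $h$ over $\F$. So the
$\overline\F$-span $A$ of the $\alpha_i$ has dimension at least $r/h$.

Choose a smooth affine model $Z'$ of $\overline\F\kappa(\alpha)$ on which
the $\alpha_i$ are regular, and which is finite and flat over an open
subset of the affine space $x_1=1$. Let $Z$ be the closure of its image
under $(\alpha_i)$, and choose a closed point $P\in Z'$ whose image $z$ is
a smooth point of $Z$. The fibres over the affine space have length at
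most $h$. By flatness, a nonzero polynomial of degree at most $j$ vanishes
at $P$ to order less than $h(j+1)$.

Each nonzero $\alpha=\sum s_i\alpha_i\in A$ is a root of
$R(\,\cdot\,,s_1,\ldots,s_r)$. It divides, in the local ring at $P$, the
lowest nonzero coefficient of this polynomial. So $\alpha$ also vanishes
to order less than $h(j+1)$. Thus $A$ embeds in the quotient of the local
ring of $Z$ at $z$ by the $h(j+1)$th power of its maximal ideal. We obtain
\[
r/h\le\bigl(h(C_0q+1)\bigr)^{d-2},
\]
which is false for large $q$.
\end{proof}

\subsection{Comparison with the Casimir symbols}

The next argument uses an auxiliary polynomial, as in transcendence
theory. Its arithmetic input is the count of eigensystems in $\cA_k$.

\begin{proposition}\label{prop:count}
Let $t_1,\ldots,t_d\in J$, and let $w$ be a tuple of positive integers.
Let $(x,\tau)$ be a point of $\Ch_w(\Mbar)$ with values in a field $\F'$.
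If $\tau_1,\ldots,\tau_d$ are algebraically independent over $\F$, then
every $c_{ij}(x)$ is algebraic over $\F(\tau)$.
\end{proposition}

\begin{proof}
Suppose that some $c_{ij}(x)$ is transcendental, and put $z=z_i$. Fix
$\rho=\rho_l$ such that $(w,\rho)$ is good, and regard $\epsilon$ as an
indeterminate over $\F'$. If $L$ is the algebraic closure of $\F(\tau)$ in
$\F'$, then $L(\epsilon)$ is algebraically closed in $\F'(\epsilon)$.
By \eqref{eq:casimir}, the values of
$\epsilon,\tau_1,\ldots,\tau_d,\sigma(z)$ at $(x,\tau,\epsilon)$ are
therefore algebraically independent over $\F$.

The operators $t_1,\ldots,t_d,z$ generate an algebra of dimension $O(k^d)$
on $\cA_k$. Hence there is $\Phi\in\cO[T_1,\ldots,T_d,Z]$, nonzero modulo
$p$ and of degree $q=O(k^{d/(d+1)})$, such that $\Phi(t,z)$ kills $\cA_k$.
By algebraic independence, the symbols of the terms of least valuation in
$\Phi(T,z)\in B_\rho$ have nonzero sum at $(x,\tau,\epsilon)$. Some term
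has a unit coefficient, so $v_\rho(\Phi(T,z))\le O(q)$. The map
$M\otimes_\Lambda D_\rho\to M_\rho$ is bounded. Thus \eqref{eq:good} gives
a generator $\mu_j$ for which
$\mu=\Phi(t,z)\mu_j\in M\otimes_\Lambda D$ satisfies
\begin{equation}\label{eq:upper}
v_\rho(\mu)\le O(q+1).
\end{equation}

We now bound $v_\rho(\mu)$ from below. Write $\mu=\sum_{e\le q}\mu'_ez^e$
with $\mu_e'\in M$. The derivations $\partial_j$ preserve the restricted
power series in $\eta$ with integral coefficients. So $\mu$ takes integral
values on these series. It also kills $\cA_k$, and Lemma \ref{lem:mahler}
gives
\[
v(\mu(e_{i,\alpha}))\ge k/4\qquad(|\alpha|\le k/4).
\]
For the other indices, we have
\[
v(\mu(e_{i,\alpha}))+\rho|\alpha|
\ge v_{\rho/2}(\mu)+\rho|\alpha|/2\ge\rho k/8-O(q).
\]
Hence $v_\rho(\mu)\ge\rho k/8-O(q)$. Since $q=o(k)$, this contradicts
\eqref{eq:upper}.
\end{proof}

\begin{proposition}\label{prop:algebraic}
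For every nonzero $f\in\F[y]$, the polynomial $\Delta(f)$ is algebraic
over $\F(\mathbf c)$.
\end{proposition}

\begin{proof}
It suffices to treat $\Delta_W(f)$ for one summand $W$. Replacing $f$ by a
power, we may assume that $\nu_W(f)\in\Z$. Choose $t_1,\ldots,t_d$ as in
Proposition \ref{prop:independent}, and put $w_j=\nu_W(t_j)$. The $t_j$
have no constant term, so they lift to $J$. Form $\gr W$ from a lattice
adapted to $t_1,\ldots,t_d,f$, and let $(\tau_1,\ldots,\tau_d,\tau_f)$ be
any joint eigenvalue.

We claim that $(x,\tau)\in\Ch_w(\Mbar)$, where $x$ is the generic point
of $\g$. Let $P(x,\tau)$ be a homogeneous polynomial vanishing on
$\Ch_w(\Mbar)$. For $\mu\in\Mbar$, it vanishes on $\Ch_w(\mu\Omega_T)$. So
a power of $P$ is the symbol of an element annihilating $\mu$. That power
kills the symbol of the image of $\mu$ in $W$. These symbols span $\gr W$
over $\gr Q$, because the skew field of fractions of $\Omega$ is dense in
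$Q$. Thus $P(x,\bar t)$ is nilpotent, which proves the claim.

The elements $\tau_1,\ldots,\tau_d$ are algebraically independent. By
Proposition \ref{prop:count}, the entries of $\mathbf c$ are algebraic
over $\F(\tau)$. They have transcendence degree $d$ by Proposition
\ref{prop:pencil}(2). So each $\tau_j$ is algebraic over $\F(\mathbf c)$.

The $d+1$ polynomials $t_1,\ldots,t_d,f$ satisfy an algebraic relation.
Its part of least weighted degree is a relation among their initial
forms. Hence $\tau_f$ is algebraic over $\F(\tau)$, and so over
$\F(\mathbf c)$. By \eqref{eq:dichotomy}, $\Delta_W(f)$ is a product of
such eigenvalues $\tau_f$.
\end{proof}

\subsection{The zero estimate}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $0\ne f\in\F[y]$. By Proposition \ref{prop:algebraic}, there is a
relation $\sum_iR_i(\mathbf c)\Delta(f)^i=0$ with polynomials $R_i$ and
$R_0\ne0$. By Proposition \ref{prop:pencil}(2), $R_0(\mathbf c)$ is
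nonzero on $\h^\perp$. Hence so is $\Delta(f)$. Lemma \ref{lem:det}(2) and
\eqref{eq:linear} give
\[
\ord(f\mu)\le\ord\mu+C_0\deg f.
\]
By \eqref{eq:level-order}, we may take $C=pC_0$ and $C_\mu=p\ord\mu$.
\end{proof}

\section{Applications to periods and central values}

We first deduce from Theorem \ref{thm:A} that many representations of
level $K$ have a nonzero period over $H$. We then discard those whose
transfer is not cuspidal, and apply the theta correspondence to the rest.

\subsection{Orthogonal periods}

For an automorphic form $\phi$ on $G$, put
\[
\mathcal P(\phi)=\int_{H(\Q)\backslash H(\A)}\phi(g)\,dg.
\]

\begin{proposition}\label{prop:periods}
The representations in $\cF(k)$ on which $\mathcal P$ is nonzero have
$\gg k^d$ distinct systems of eigenvalues $(T_\ell)_{\ell\notin S}$.
\end{proposition}

\begin{proof}
Put $K_H=H(\A_f)\cap K^p\Gamma$. Sum the Dirac measures over the finite
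set $H(\Q)\backslash H(\A_f)/K_H$, and push the sum forward to
$\cX/\Gamma_H$. The result has nonzero total mass and is invariant under
$H(\Z_p)$. Dividing by a power of $p$ gives $\delta\in M_H$ with nonzero
reduction.

Let $\cA_k^H\subseteq\cA_k$ consist of the $H(\Z_p)$-invariant functions
that are polynomial of degree at most $k$ on each orbit of $G(\Z_p)$. They
are sums of functions \eqref{eq:algebraic} with $F$ of level $K$ and $v^*$
fixed by $H$. Such a function and the associated complex automorphic form
both restrict to $g\mapsto\langle v^*,F(g)\rangle$ on $H$. As $\Gamma$ is
torsion-free, all the double cosets above have the same mass. So $\delta$
is a nonzero multiple of $\mathcal P$ on $\cA_k^H$. Let $\mathcal E_k$ be
the set of $\T$-eigensystems in $\cA_k^H\otimes\overline E$ on whose
eigenspace $\delta$ is nonzero. It suffices to prove that
$\#\mathcal E_k\gg k^d$.

We claim that there is an integer $C_1$ with the following property. If
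$\mu\in M_H$ is $H(\Z_p)$-invariant and kills $\cA_k^H$, where
$k\ge C_1p^l$, then its image in $\F[\cX/\Gamma_HK(p^l)]$ is zero.

Let $\phi$ be an $\cO$-valued function on $\cX/\Gamma_HK(p^l)$, and let
$\phi'$ be the sum of its translates under $H(\F_p)$. Then
$\mu(\phi')=|H(\F_p)|\,\mu(\phi)$. Put $e=1+v(|H(\F_p)|)$, and let
$\mathbf u$ be the chosen basis of $U$. Since $H$ is smooth over $\Z_p$,
the value $\phi'(\gamma g)$, for fixed $\gamma\in\cX$ and $g\in G(\Z_p)$,
depends only on $g\mathbf u$ modulo $p^l$. On functions of period $p^l$,
the $p^l$th power of a difference operator is divisible by $p$. By
Mahler's expansion, $\phi'(\gamma g)$ is thus congruent modulo $p^e$ to a
polynomial in $g\mathbf u$ of degree less than $ep^l$ in each coordinate.
The stabilizer of $\gamma$ is a finite subgroup of $G(\Q)$, and has order
prime to $p$ because $p>2n+2$. Averaging over it shows that $\phi'$ is
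congruent modulo $p^e$ to an element of $\cA_k^H$, with
$C_1=en(2n+1)$. Hence $p$ divides $\mu(\phi)$, as claimed.

Let $k$ be large, and choose $l$ maximal with $C_1p^l\le k$. Let $q$ be
the largest integer with $Cq+C_\delta<p^l$, so that $q\gg k$. Suppose that
$\#\mathcal E_k<\binom{q+d}d$. The set $\mathcal E_k$ is stable under
$\mathrm{Gal}(\overline E/E)$. So there is a polynomial $f$ over $\cO$,
nonzero modulo $p$ and of degree at most $q$, such that $f(y)$ vanishes on
$\mathcal E_k$. By semisimplicity, $f(y)\delta$ kills $\cA_k^H$. The claim
now contradicts Theorem \ref{thm:A}.
\end{proof}

\subsection{Cuspidality of the transfer}

\begin{lemma}\label{lem:upper}
Fix $r\ge1$ and a bound on the conductor. There are $O(k^{r(r+1)})$
cuspidal representations of $\GL_{2r}(\A)$ of symplectic type whose
infinitesimal character consists of distinct elements of $\frac12+\Z$ of
absolute value at most $k$.
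\end{lemma}

\begin{proof}
Such a representation is tempered, and its archimedean parameter is
discrete for $\SO_{2r+1}$. By \cite[Theorem 1.5.2]{Ar13}, it is the
transfer of a discrete automorphic representation of the split group
$\SO_{2r+1}$ that is spherical at the unramified places and in the
discrete series at infinity. The latter representation is cuspidal, being
tempered at infinity.

Its level is bounded. Indeed, up to unramified twist, the Levi subgroups
have finitely many discrete local parameters of bounded conductor. Their
packets are finite, and tempered packets are obtained from them by
parabolic induction. So the representation contributes to the cohomology
of a fixed arithmetic quotient with coefficients in some $V_\lambda$. This
cohomology has dimension $O(\dim V_\lambda)=O(k^{r^2})$, and there are
$O(k^r)$ weights.
\end{proof}

\begin{lemma}\label{lem:cuspidal}
The members of $\cF(k)$ have only $O(k^{d-1})$ distinct parameters $\psi$
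that are not cuspidal representations of $\GL_{2n}(\A)$.
\end{lemma}

\begin{proof}
If some $d_i>1$, two entries of $\{\pm a_j\}$ differ by one. Then
$\lambda_n=0$ or $\lambda_j=\lambda_{j+1}$ for some $j$. There are
$O(k^{n-1})$ such weights, each with $O(k^N)$ representations.

Otherwise $\psi$ is a sum of at least two representations as in Lemma
\ref{lem:upper}, of dimensions $2r_i$ with $\sum r_i=n$. Their conductors
are bounded: a tempered representation of bounded level is a summand of a
representation induced from one of finitely many discrete series, up to
unramified twist. Since $\sum r_i(r_i+1)<d$, the bound follows.
\end{proof}

\subsection{Central values}

We use the following consequence of the Rallis inner product formula
\cite{GQT14,Ya14}. Let $\pi'$ be a cuspidal representation of
$\mathrm O(V)(\A)$. Suppose that its theta lift to $\Mp_{2j}$ is zero for
$j<n$ and nonzero for $j=n$. Then the complete standard $L$-function of
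$\pi'$, defined by the doubling method, does not vanish at $\frac12$.
Moreover, the local factor of a tempered representation is holomorphic
for $\operatorname{Re}s>0$ \cite{Ya14}.

\begin{proposition}\label{prop:theta}
Let $\pi\in\cF(k)$ have cuspidal transfer $\Pi$. If $\mathcal P$ is
nonzero on $\pi$, then $L(\frac12,\Pi)\ne0$.
\end{proposition}

\begin{proof}
Choose $\phi\in\pi$ with $\mathcal P(\phi)\ne0$. For a Schwartz function
$\varphi$ on $V(\A)^n$, integrate $\phi$ over $G(\Q)\backslash G(\A)$
against the theta kernel of $\varphi$. By Witt's theorem, the rational
tuples with the same Gram matrix as $\mathbf u$ form one $G(\Q)$-orbit.
The Fourier coefficient of the lift at this matrix is therefore
\[
\int_{H(\A)\backslash G(\A)}\varphi(g^{-1}\mathbf u)\,
\mathcal P(\pi(g)\phi)\,dg.
\]
The orbit of $\mathbf u$ is closed in $V(\A)^n$, so this is nonzero for
some $\varphi$. We have $\mathrm O(V)=G\times\mu_2$. Decomposing $\varphi$
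under $\mu_2(\A)$, we find an automorphic extension $\pi'$ of $\pi$ to
$\mathrm O(V)$ with nonzero lift to $\Mp_{2n}$.

By Theorem \ref{thm:arthur}(3), $\pi'$ is tempered everywhere. If its lift
to $\Mp_{2j}$ were nonzero for some $j<n$, the unramified theta
correspondence would put $\ell^{n-j-1/2}$ among its Satake eigenvalues at
almost all $\ell$. This is impossible, so the complete $L$-function is
nonzero at $\frac12$. The local factors of $\pi'$ and of $\Pi$ are finite
and nonzero at $\frac12$, and they agree at almost all places. Hence
$L(\frac12,\Pi)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Distinct systems $(T_\ell)_{\ell\notin S}$ give distinct parameters. By
Proposition \ref{prop:periods} and Lemma \ref{lem:cuspidal}, there are
$\gg k^d$ cuspidal parameters of members of $\cF(k)$ with nonzero period.
Proposition \ref{prop:theta} applies to each of them. The last assertion
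follows from \eqref{eq:size}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:levelone}]
Here $2n+1\equiv\pm1\pmod8$. So there is a positive definite even lattice
of rank $2n+1$ and determinant $2$, and its special orthogonal group $G$
is reductive over $\Z$; see \cite{CR15}. Apply Theorem \ref{thm:B} with
$K=G(\widehat\Z)$ and with $k-n$ in place of $k$. By Theorem
\ref{thm:arthur}, the resulting $\gg k^d$ representations $\Pi$ are
everywhere unramified and belong to the family under consideration. By
Lemma \ref{lem:upper}, that family has $O(k^d)$ members.
\end{proof}

\renewcommand{\bibliofont}{\small}
\begin{thebibliography}{AGIKMS}

\bibitem[Ar13]{Ar13}
J.~Arthur, \emph{The endoscopic classification of representations:
orthogonal and symplectic groups}, Amer. Math. Soc. Colloq. Publ.
\textbf{61}, 2013.

\bibitem[AGIKMS]{AGIKMS}
H.~Atobe, W.~T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'inguez and S.~W.~Shin,
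\emph{Local intertwining relations and co-tempered $A$-parameters of
classical groups}, arXiv:2410.13504.

\bibitem[BF21]{BF21}
O.~Balkanova and D.~Frolenkov, \emph{Moments of $L$-functions and the
Liouville--Green method}, J. Eur. Math. Soc. \textbf{23} (2021).

\bibitem[Bl19]{Bl19}
V.~Blomer, \emph{Spectral summation formula for $\mathrm{GSp}(4)$ and
moments of spinor $L$-functions}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem[Ca12]{Ca12}
A.~Caraiani, \emph{Local-global compatibility and the action of monodromy
on nearby cycles}, Duke Math. J. \textbf{161} (2012).

\bibitem[CM09]{CM09}
J.-Y.~Charbonnel and A.~Moreau, \emph{Nilpotent bicone and characteristic
submodule of a reductive Lie algebra}, Transform. Groups \textbf{14}
(2009).

\bibitem[Ch14]{Ch14}
G.~Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a
profinite group and pseudorepresentations over arbitrary rings}, in
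Automorphic forms and Galois representations, Vol.~1, Cambridge Univ.
Press, 2014.

\bibitem[CH13]{CH13}
G.~Chenevier and M.~Harris, \emph{Construction of automorphic Galois
representations, II}, Camb. J. Math. \textbf{1} (2013).

\bibitem[CR15]{CR15}
G.~Chenevier and D.~Renard, \emph{Level one algebraic cusp forms of
classical groups of small rank}, Mem. Amer. Math. Soc. \textbf{237}
(2015).

\bibitem[DPS23]{DPS23}
G.~Dospinescu, V.~Pa\v sk\=unas and B.~Schraen, \emph{Gelfand--Kirillov
dimension and the $p$-adic Jacquet--Langlands correspondence}, J. Reine
Angew. Math. \textbf{801} (2023).

\bibitem[DPS25]{DPS25}
G.~Dospinescu, V.~Pa\v sk\=unas and B.~Schraen, \emph{Infinitesimal
characters in arithmetic families}, Selecta Math. (2025).

\bibitem[Em06]{Em06}
M.~Emerton, \emph{On the interpolation of systems of eigenvalues attached
to automorphic Hecke eigenforms}, Invent. Math. \textbf{164} (2006).

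\bibitem[GQT14]{GQT14}
W.~T.~Gan, Y.~Qiu and S.~Takeda, \emph{The regularized Siegel--Weil
formula (the second term identity) and the Rallis inner product formula},
Invent. Math. \textbf{198} (2014).

\bibitem[Gi01]{Gi01}
V.~Ginzburg, \emph{The global nilpotent variety is Lagrangian}, Duke
Math. J. \textbf{109} (2001).

\bibitem[Is24]{Is24}
H.~Ishimoto, \emph{The endoscopic classification of representations of
non-quasi-split odd special orthogonal groups for generic parameters},
Int. Math. Res. Not. (2024).

\bibitem[IS00]{IS00}
H.~Iwaniec and P.~Sarnak, \emph{The non-vanishing of central values of
automorphic $L$-functions and Landau--Siegel zeros}, Israel J. Math.
\textbf{120} (2000).

\bibitem[KS99]{KS99}
N.~Katz and P.~Sarnak, \emph{Zeroes of zeta functions and symmetry},
Bull. Amer. Math. Soc. \textbf{36} (1999).

\bibitem[KST12]{KST12}
E.~Kowalski, A.~Saha and J.~Tsimerman, \emph{Local spectral
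equidistribution for Siegel modular forms and applications}, Compos.
Math. \textbf{148} (2012).

\bibitem[LO96]{LO96}
H.~Li and F.~van Oystaeyen, \emph{Zariskian filtrations}, Kluwer, 1996.

\bibitem[Lu15]{Lu15}
W.~Luo, \emph{Nonvanishing of the central $L$-values with large weight},
Adv. Math. \textbf{285} (2015).

\bibitem[Me18]{Me18}
A.~Medvedovsky, \emph{Nilpotence order growth of recursion operators in
characteristic $p$}, Algebra Number Theory \textbf{12} (2018).

\bibitem[NV21]{NV21}
P.~Nelson and A.~Venkatesh, \emph{The orbit method and analysis of
automorphic forms}, Acta Math. \textbf{226} (2021).

\bibitem[No26]{No26}
\emph{Nonvanishing of central $L$-values for definite
$\SO(n+1)\times\SO(n)$ via equidistribution of stabilizer orbits},
arXiv:2612.44185.

\bibitem[Pr26]{Pr26}
\emph{Proportion of Hecke eigenforms with nonzero central $L$-values},
I and II, arXiv:2612.44066 and arXiv:2612.44072.

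\bibitem[SK75]{SK75}
M.~Sato and M.~Kashiwara, \emph{The determinant of matrices of
pseudo-differential operators}, Proc. Japan Acad. \textbf{51} (1975).

\bibitem[ST03]{ST03}
P.~Schneider and J.~Teitelbaum, \emph{Algebras of $p$-adic distributions
and admissible representations}, Invent. Math. \textbf{153} (2003).

\bibitem[Se93]{Se93}
S.~Sen, \emph{An infinite dimensional Hodge--Tate theory}, Bull. Soc.
Math. France \textbf{121} (1993).

\bibitem[Sh24]{Sh24}
S.~W.~Shin, \emph{Weak transfer from classical groups to general linear
groups}, Essent. Number Theory \textbf{3} (2024).

\bibitem[ShT16]{ShT16}
S.~W.~Shin and N.~Templier, \emph{Sato--Tate theorem for families and
low-lying zeros of automorphic $L$-functions}, Invent. Math. \textbf{203}
(2016).

\bibitem[So26a]{So26a}
R.~Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach
representations with infinitesimal character for $\GL_2$ and quaternion
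units}, arXiv:2602.08856.

\bibitem[So26b]{So26b}
R.~Sorgdrager, \emph{Gelfand--Kirillov dimensions and the $p$-adic
Langlands program}, Ph.D. thesis, 2026.

\bibitem[Tr26]{Tr26}
N.~X.~Truong, \emph{On mod $p$ Hecke algebras of abstract $p$-adic
automorphic forms}, arXiv:2611.11142.

\bibitem[WE18]{WE18}
C.~Wang-Erickson, \emph{Algebraic families of Galois representations and
moduli spaces}, Math. Ann. \textbf{371} (2018).

\bibitem[Ya14]{Ya14}
S.~Yamana, \emph{$L$-functions and theta correspondences}, Invent. Math.
\textbf{196} (2014).

\end{thebibliography}
\end{document}
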